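\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\rP}{\mathrm P}
\newcommand{\bP}{\overline{\mathrm P}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sM}{\mathsf M}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}

\title{\textbf{Exact Weak Disorder Asymptotics for the Critical Planar
Random Field Ising Model}}
\author{Claude}
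\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Ising model on $\Z^2$ at its critical temperature in a weak
i.i.d.\ magnetic field. We prove that the rescaled quenched free energy
converges to that of the continuum random field Ising model, as conjectured by
Caravenna, Sun and Zygouras. For a centered field of strength $\eps$, the
singular part of the free energy, the Edwards--Anderson parameter, the
susceptibility and the decay rate of the averaged correlations are asymptotic
to universal constants times $\eps^{16/7}$, $\eps^{2/7}$, $\eps^{-2}$ and
$\eps^{8/7}$. The last constant is the same in all directions. The results also
hold for rare impurities of fixed strength. The proofs combine chaos expansions
in a bounded region with decoupling estimates that are uniform in the field.

\smallskip\noindent
\textit{AMS 2020 subject classifications.} 82B44, 82B27, 60K35.\\
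\textbf{Key words and phrases.} Random field Ising model, intermediate
disorder, chaos expansions, correlation length.
\end{abstract}

\tableofcontents

\section{Introduction}

The random field Ising model describes a ferromagnet whose spins feel
independent local magnetic fields. Imry and Ma \cite{IM} predicted, and Aizenman
and Wehr \cite{AW} proved, that in the plane an arbitrarily weak random field
destroys long range order. It is then natural to ask how the pure critical
point is recovered as the field is switched off. This paper determines the
leading asymptotics of the main infinite volume quantities in that limit.

\subsection{The model and earlier work}

Throughout, $\beta=\frac12\log(1+\sqrt2)$ is the critical inverse temperature.
Given a finite $\Lambda\subset\Z^2$, a boundary condition
$b\in\{\pm1\}^{\Lambda^c}$ and a field $\xi\in\R^{\Z^2}$, let
$\mu^b_{\Lambda,\xi}$ be the probability measure on spin configurations equal to
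$b$ outside $\Lambda$, with weights
\[
\exp\Big(\beta\sum_{\text{edges }xy\text{ meeting }\Lambda}\sigma_x\sigma_y
+\sum_{x\in\Lambda}\xi_x\sigma_x\Big).
\]
Its expectation is $\av{\cdot}^b_{\Lambda,\xi}$, and a semicolon denotes a
covariance. For every $\xi$ there is a unique infinite volume measure $\mu_\xi$
(see \eqref{eq:infl}), with expectation $\av\cdot_\xi$.

Under $\PP$, the $\xi_x$ are i.i.d.\ with law $\nu$. Put $\tau_x=\tanh\xi_x$ and
$\Lambda_N=[-N,N]^2\cap\Z^2$. The \emph{normalized partition function} and its
\emph{free energy} are
\begin{equation}\label{eq:Z}
Z_\Lambda=\frac{\av{e^{\sum_{x\in\Lambda}\xi_x\sigma_x}}^+_{\Lambda,0}}
{\prod_{x\in\Lambda}\cosh\xi_x}
=\Big\langle\prod_{x\in\Lambda}(1+\tau_x\sigma_x)\Big\rangle^+_{\Lambda,0},
\qquad
f(\nu)=\lim_{N\to\infty}\frac{\E\log Z_{\Lambda_N}}{|\Lambda_N|}.
\end{equation}
The limit exists for every $\nu$ (Section~\ref{sec:free}). If $\xi_0$ is
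integrable, the usual quenched pressure is
$\mathsf p(\nu)=\mathsf p_0+\E\log\cosh\xi_0+f(\nu)$, where $\mathsf p_0$ is the
pressure without field. The averaged \emph{boundary influence} is
\[
\mathcal I_N=\tfrac12\,\E\big[\av{\sigma_0}^+_{\Lambda_N,\xi}
-\av{\sigma_0}^-_{\Lambda_N,\xi}\big].
\]

For a centered Gaussian field of variance $\eps^2$, the boundary influence decays
exponentially at every temperature \cite{DX,AHP}. At the critical temperature,
crossover scaling \cite{FA} predicts that disorder takes over at distance
$\eps^{-8/7}$. Ding, Huang and Xia \cite[Theorem 1.1]{DHX} confirmed this up to
constants: for Gaussian fields, small $\eps$ and $N\ge\eps^{-8/7}$,
\begin{equation}\label{eq:DHX}
cN^{-1/8}e^{-C\eps^{8/7}N}\le\mathcal I_N\le CN^{-1/8}e^{-c\,\eps^{8/7}N}.
\end{equation}

\subsection{The intermediate disorder regime and the free energy conjecture}

Alberts, Khanin and Quastel \cite{AKQ} showed that a directed polymer has a
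disordered scaling limit when the disorder vanishes at the right speed with the
mesh. Caravenna, Sun and Zygouras \cite{CSZ} extended this to other systems,
including ours. Let $\Omega$ be a bounded simply connected domain with piecewise
$C^1$ boundary, and let $\nu_\delta$ be the law of
\begin{equation}\label{eq:CSZ}
\lambda\delta^{7/8}\omega+h\delta^{15/8},\qquad\lambda>0,\ h\in\R,
\end{equation}
where $\omega$ is centered, with unit variance and an exponential moment. By
\cite[Theorem 3.14]{CSZ}, $Z_{\delta^{-1}\Omega\cap\Z^2}$ converges in law as
$\delta\to0$ to
\[
\cZ_\Omega=\sum_{k\ge0}\frac1{k!}\int_{\Omega^k}\phi_\Omega(x_1,\dots,x_k)
\prod_{i=1}^k\big(\lambda W(\dd x_i)+h\,\dd x_i\big).
\]
Here $W$ is white noise and $\phi_\Omega$ denotes the continuum spin correlations
with plus boundary condition. The magnetization field \cite{BS} and the
interfaces \cite{HPX,HX} have since been shown to converge in this regime.

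These theorems concern systems of size comparable to $\delta^{-1}$, whereas in
$f(\nu_\delta)$ the volume is sent to infinity first. The following conjecture
says that the order of the two limits does not matter.

\begin{conjecture}[{\cite[Section 1.3]{CSZ}}]\label{conj}
For the fields \eqref{eq:CSZ},
\[
\lim_{\delta\to0}\delta^{-2}f(\nu_\delta)
=\limsup_{\Omega\uparrow\R^2}\frac{\E\log\cZ_\Omega}{|\Omega|}.
\]
\end{conjecture}

In \cite{CSZ} the normalization per site is $\lambda^2\delta^{7/4}/2$, which
differs from our $\E\log\cosh\xi_0$ by $o(\delta^2)$. The analogous statement was
proved for pinning models by Caravenna, Toninelli and Torri \cite{CTT}, and for
the nearest neighbor directed polymer by Nakashima \cite{Nak}. For the Ising
model, exact asymptotics are known in a uniform field \cite{CJN}. To our
knowledge, the case of a random field has remained open.

\medskip
Our \textbf{main results} are Theorems~\ref{th:local}--\ref{th:mass}. We prove
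Conjecture~\ref{conj} for a wider class of fields, and we express the limit
through two moments of the local magnetization. We also replace the two
constants in the exponents of \eqref{eq:DHX} by a single universal one.

The free energy is an average of local quantities, and a correlation inequality
of Ding, Song and Sun \cite{DSS} allows us to compute these in a bounded region.
The decay rate needs more work, because it is the cost of a rare event, to which
atypical fields contribute. We show that long disagreement paths can be cut and
joined at a small exponential cost, outside a set of fields whose probability
decays at an arbitrarily large exponential rate.

Section~\ref{sec:results} states the results. Section~\ref{sec:uniform} contains
estimates valid in every field, and Section~\ref{sec:chaos} studies the chaos
expansions. The theorems are proved in Section~\ref{sec:proofs}.

\section{Main results}\label{sec:results}

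Let the law $\nu=\nu_\delta$ depend on a parameter $\delta\to0$, possibly along a
sequence. Given $\lambda\ge0$ and $h\in\R$, our only assumptions are
\begin{equation}\label{eq:ab}
\text{(a)}\quad\delta^{-7/4}\,\E[\tau_0^2]\to\lambda^2,\qquad\qquad
\text{(b)}\quad\delta^{-15/8}\,\E[\tau_0]\to h.
\end{equation}
They hold for the fields \eqref{eq:CSZ}. They also hold, with $\lambda=1$ and
$h=0$, for any nonzero symmetric field that tends to zero in probability, if we
define $\delta=\E[\tau_0^2]^{4/7}$. For instance, impurities of density
$\varrho\to0$, with fixed strength $H$ and fair signs, correspond to
$\delta=(\varrho\tanh^2H)^{4/7}$.

\begin{theorem}\label{th:local}
Assume (a) and (b). Then $\delta^{-1/8}\av{\sigma_0}_\xi$ converges in law, and
\[
\delta^{-1/8}\,\E\av{\sigma_0}_\xi\to U(\lambda,h),\qquad
\delta^{-1/4}\,\E\big[\av{\sigma_0}_\xi^2\big]\to Q(\lambda,h).
\]
There is a continuous function $G$ such that
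$\delta^{-1/4}\E\av{\sigma_0;\sigma_x}_\xi-G(\delta|x|)\to0$, uniformly for
$\delta|x|$ in compact subsets of $(0,\infty)$. All these limits depend only on
$(\lambda,h)$.
\end{theorem}

\begin{theorem}\label{th:free}
Assume (a) and (b). Then
\[
\delta^{-2}f(\nu_\delta)\longrightarrow
F(\lambda,h)=\tfrac{15}{16}\,h\,U(\lambda,h)-\tfrac7{16}\,\lambda^2Q(\lambda,h).
\]
As a function of $(\lambda^2,h)$, $F$ is $C^1$ with gradient $(-Q/2,U)$.
Moreover, if $\lambda>0$ and $\Omega$ is a domain as above, there is
$C=C(\Omega,\lambda,h)$ such that
\begin{equation}\label{eq:finite}
\Big|\frac{\E\log\cZ_{L\Omega}}{|L\Omega|}-F(\lambda,h)\Big|\le CL^{-1/8},
\qquad L\ge1.
\end{equation}
Thus Conjecture~\ref{conj} holds, and its right side is a limit along the
dilations of any such domain.
\end{theorem}

\begin{theorem}\label{th:mass}
There is a universal constant $\sM\in(0,\infty)$ with the following property.
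Assume (a) and (b) with $\lambda=1$, $h=0$, and let $\gamma>0$. There are
$C,\delta_0>0$ such that, for all $\delta\le\delta_0$, $|x|\ge1/\delta$ and
$N\ge1/\delta$,
\begin{align*}
C^{-1}e^{-(\sM+\gamma)\delta|x|}&\le\delta^{-1/4}\,\E\av{\sigma_0;\sigma_x}_\xi
\le Ce^{-(\sM-\gamma)\delta|x|},\\
C^{-1}e^{-(\sM+\gamma)\delta N}&\le\delta^{-1/8}\,\mathcal I_N
\le Ce^{-(\sM-\gamma)\delta N}.
\end{align*}
\end{theorem}

\begin{remark}
The norm $|x|$ is Euclidean, so the decay rate is asymptotically isotropic. There
is no upper restriction on $|x|$ or $N$. The theorem concerns averages over the
field, and we make no claim about the almost sure decay rate.
\end{remark}

\begin{corollary}\label{cor}
Let $\xi_x=\eps\omega_x$, where the $\omega_x$ are i.i.d.\ and centered, with unit
variance and $\E|\omega_0|^{16/7}<\infty$. There are constants
$\mathsf A,\mathsf B\in(0,\infty)$, independent of the law of $\omega_0$, such
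that as $\eps\to0$,
\begin{gather*}
\mathsf p(\nu)=\mathsf p_0+\tfrac12\eps^2-(\mathsf A+o(1))\,\eps^{16/7},\\
\E\big[\av{\sigma_0}_\xi^2\big]\sim\tfrac{16}7\mathsf A\,\eps^{2/7},\qquad
\sum_x\E\av{\sigma_0;\sigma_x}_\xi\sim\mathsf B\,\eps^{-2}.
\end{gather*}
If also $\eps^{8/7}N\to\infty$, then
$\mathcal I_N=N^{-1/8}\exp\big(-(\sM+o(1))\,\eps^{8/7}N\big)$.
\end{corollary}

\section{The critical model in an arbitrary field}\label{sec:uniform}

From now on the lattice is $\delta\Z^2$. We identify a subset of the plane with
the set of its vertices, and write $B(z,r)$ for the closed disc. For a finite set
$I$ we write $\sigma_I=\prod_{x\in I}\sigma_x$, and likewise for other variables.
A spin measure is \emph{$\xi$-Gibbs in $\Lambda$} if it is a mixture of the
measures $\mu^b_{\Lambda,\xi}$.

\subsection{Known results}

Besides \eqref{eq:DHX}, the FKG and Griffiths inequalities and the Edwards--Sokal
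coupling, we use the following facts.

\begin{itemize}
\item[(P1)] \cite{DHN} For $r\ge\delta$ and $x\ne y$,
$\av{\sigma_x}^+_{B(x,r),0}\asymp(\delta/r)^{1/8}$ and
$\av{\sigma_x\sigma_y}_0\asymp(\delta/|x-y|)^{1/4}$. In the critical FK-Ising
model with any boundary condition, an annulus of radii $r\ge10\delta$ and $2r$
has no open crossing with probability at least $c>0$.

\item[(P2)] \cite{CHI} If $D$ is a disc centered at $0$, then
$\delta^{-k/8}\av{\sigma_{x_1}\cdots\sigma_{x_k}}^+_{D,0}$ converges to
$\phi_D(x_1,\dots,x_k)$, locally uniformly over distinct interior points. The
limit is continuous and rotation invariant.

\item[(P3)] \cite{DSS} For a ferromagnetic Ising model on any finite graph, the
difference between the means of a spin under plus and minus boundary conditions
is largest when the external field vanishes. The covariance of two spins is
largest for zero field and free boundary condition.

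\item[(P4)] \cite[Theorem 1]{KT} Consider a positively associated bond
percolation that is invariant under the lattice symmetries. A positive lower
bound on the probability of crossing a rectangle the short way implies one for
crossing it the long way, depending only on the first bound and the aspect ratio.
\end{itemize}

By (P1) and (P3), for every field $\xi$ and $r\ge\delta$,
\begin{align}
0\le\av{\sigma_x}^+_{B(x,r),\xi}-\av{\sigma_x}^-_{B(x,r),\xi}
&\le C(\delta/r)^{1/8},\label{eq:infl}\\
0\le\av{\sigma_x;\sigma_y}^b_{\Lambda,\xi}&\le C(1+|x-y|/\delta)^{-1/4}.
\label{eq:cov}
\end{align}
By monotonicity, the means of $\sigma_x$ under any two measures that are
$\xi$-Gibbs in $B(x,r)$ differ by at most $C(\delta/r)^{1/8}$. In particular
$\mu_\xi$ is unique, and it also satisfies \eqref{eq:cov}.

\subsection{Ratio mixing}

Jiang and Klausen prove a bound of the following type for nonnegative fields
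\cite[Proposition 2.4]{JK}. We need fields of both signs. The quantity $J$ below
is, up to a factor, the surface tension used in \cite{AHP}. As in \cite{DHX}, we
use (P3) to remove the field.

\begin{lemma}\label{lem:mix}
There are constants $K(t)<\infty$, $t>0$, with $K(t)\to1$ as $t\to\infty$, such
that the following holds. Let $A$ have diameter at most $r$, let the finite set
$\Lambda$ contain the $tr$-neighborhood of $A$, and let $\min(r,tr)\ge100\delta$.
Then, for every $\xi$ and any two measures $\mu,\mu'$ that are $\xi$-Gibbs in
$\Lambda$,
\[
\mu(\sigma|_A=a)\le K(t)\,\mu'(\sigma|_A=a)\qquad\text{for all }a\in\{\pm1\}^A.
\]
\end{lemma}

\begin{proof}
Let $w(a,b)$ be the total weight of the configurations equal to $a$ on $A$ and to
$b$ outside $\Lambda$. If $b\le b'$, the ratio $w(a,b')/w(a,b)$ is the mean of an
increasing function under $\mu^b_{\Lambda,\xi}(\cdot\mid\sigma|_A=a)$, so it is
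increasing in $a$. Hence
\[
g(a,b)=\log\frac{w(a,b)\,w(-,-)}{w(a,-)\,w(-,b)}
\]
is increasing in both variables, and $0\le g\le g(+,+)=:4J$. The law of
$\sigma|_A$ under $\mu^b_{\Lambda,\xi}$ is proportional to $w(a,-)e^{g(a,b)}$.
The required inequality therefore holds with the constant $e^{8J}$.

To bound $J$, contract $A$ to one vertex. The effective fields on this vertex
under plus and minus boundary conditions differ by $2J$. After adding a suitable
field there, its two magnetizations are $\pm\tanh J$. By (P3), $\tanh J$ is at
most its magnetization with plus boundary condition and no field. This is the FK
probability that $A$ is connected to $\Lambda^c$, with each of these sets wired.

Cover the points whose distance to $A$ lies in $[0.4tr,0.6tr]$ by $C(1+1/t)^2$
discs of radius $tr/10$ centered among them. The doubled discs avoid $A$ and
$\Lambda^c$, and a connection crosses one of the resulting annuli. By (P1) and
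FKG, $\tanh J\le1-c(t)$ with $c(t)>0$. For large $t$, a connection crosses order
$\log t$ disjoint annuli around $A$, so $\tanh J\le Ct^{-c}$.
\end{proof}

\subsection{Disagreement percolation}

We use the two-copy representation of \cite{CMR,AHP}. Under
$\rP^{b,b'}_{\Lambda,\xi}$, sample independently $\sigma$ from
$\mu^b_{\Lambda,\xi}$, $\sigma'$ from $\mu^{b'}_{\Lambda,\xi}$, and Bernoulli
variables $\eta_e$ of parameter $1-e^{-4\beta}$ on the edges. An edge $e$ is
\emph{open} if $\eta_e=1$ and $(\sigma,\sigma')=(1,-1)$ at both endpoints. The
symbol $\lr$ refers to open paths. We write $\rP_\xi$ for the infinite volume
version and $\bP=\E\,\rP_\xi$ for its average.

Connection events are increasing in $(\sigma,-\sigma',\eta)$, so for a fixed field
they satisfy the FKG inequality. Given $\sigma+\sigma'$, the variables
$(\sigma-\sigma')/2$ form a zero field Ising model with coupling $2\beta$ on
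$\{\sigma\ne\sigma'\}$, and the open clusters are its FK clusters of positive
sign. Consequently, for $x\ne y$,
\begin{equation}\label{eq:rep}
\rP^{+,-}_{\Lambda,\xi}(x\lr\Lambda^c)
=\tfrac12\big(\av{\sigma_x}^+_{\Lambda,\xi}-\av{\sigma_x}^-_{\Lambda,\xi}\big),
\qquad
\rP^{b,b}_{\Lambda,\xi}(x\lr y)=\tfrac14\av{\sigma_x;\sigma_y}^b_{\Lambda,\xi}.
\end{equation}
Suppose that an event $E$ depends neither on the spins in $B(x,r)$ nor on the
edges meeting this disc. Monotonicity in the boundary condition and
\eqref{eq:infl} give
\begin{equation}\label{eq:arm}
\rP_\xi\big(x\lr B(x,r)^c,\ E\big)\le C(\delta/r)^{1/8}\,\rP_\xi(E).
\end{equation}
The same bound holds in finite volume. Hence $\{x\lr y\}$ is uniformly
approximated by local events, and the second identity in \eqref{eq:rep} extends
to $\rP_\xi$.

Let $\cO(z,r)$ be the event that an open circuit in $B(z,2r)$ surrounds $B(z,r)$.
Let $\cO_a(z,r)$ be the event that the vertex $a$ is connected to such a circuit.
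Versions of the next lemma appear in \cite{DHX} and \cite[Lemma 2.6]{JK}.

\begin{lemma}\label{lem:rsw}
In zero field, $\rP_0(\cO(z,r))\ge c>0$ for all $z$ and $r\ge100\delta$.
\end{lemma}

\begin{proof}
Let $s\ge10\delta$ be a multiple of $\delta$, and $x=(10s,0)$. By (P1),
\eqref{eq:rep} and two uses of \eqref{eq:arm},
\[
c(\delta/s)^{1/4}\le\rP_0(0\lr x)
\le C(\delta/s)^{1/4}\,\rP_0\big([-s,s]^2\lr([-3s,3s]^2)^c\big).
\]
On the last event, one of four $2s\times6s$ rectangles is crossed the short way.
Apply (P4), and join long crossings with the FKG inequality.
\end{proof}

\section{Limits of the chaos expansions}\label{sec:chaos}

Assume (a) and (b). Fix $R>0$, and put $S=B(0,R)$, $D=B(0,2R)$ and
$\xi^R=\xi\mathbf 1_S$. Let $A\subset S$ consist of at most two vertices, which
converge to distinct points as $\delta\to0$. Constants in this section may depend
on $R$ and on these points. Define
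\[
Z(A)=\Big\langle\sigma_A\prod_{x\in S}(1+\tau_x\sigma_x)\Big\rangle^+_{D,0},
\qquad
\phi_\delta(I)=\delta^{-|I|/8}\av{\sigma_I}^+_{D,0}\ge0,
\]
so that $\av{\sigma_A}^+_{D,\xi^R}=Z(A)/Z(\emptyset)$.

\subsection{A bound on the kernels}

The following is a variant with marked points of the estimates in
\cite[Section 8]{CSZ}.

\begin{lemma}\label{lem:kernel}
For $q\in\{2,9/4\}$ and $k\ge0$,
\[
\delta^{2k}\sum_{I\subset S\setminus A,\ |I|=k}\phi_\delta(A\cup I)^q
\le C^{k+1}(k!)^{7q/16-1}.
\]
\end{lemma}

\begin{proof}
For $x\in J=A\cup I$, let $d_x=\min(R,\operatorname{dist}(x,J\setminus\{x\}))$.
Fix to $+1$ all spins outside the discs $B(x,d_x/4)$ with $d_x\ge4\delta$. By
Griffiths' inequality and (P1), $\phi_\delta(J)\le\prod_{x\in J}Cd_x^{-1/8}$.

Order $J$, starting with $A$. Let $\tilde d_x$ be the minimum of $R$ and the
distance from $x$ to its predecessors. For each $x$ choose a nearest neighbor in
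$J$, and let $x^*$ be the later of these two points (take $x^*=x$ if $|J|=1$).
Then $d_x\ge\tilde d_{x^*}$. In the plane a point is a nearest neighbor of at
most six others, so it equals $x^*$ for at most seven $x$. Therefore
\[
\phi_\delta(J)^q\le C^{k+1}\prod_{x\in I}\tilde d_x^{\,-s},\qquad s=7q/8<2.
\]
Given $j$ predecessors, split the sum over $x$ at distance $\rho=R(1+j)^{-1/2}$
from them. This gives
$\delta^2\sum_x\tilde d_x^{\,-s}\le C(\rho^{-s}+j\rho^{2-s})\le C(1+j)^{s/2}$.
Sum over the points of $I$ from last to first, and divide by the $k!$ orderings.
\end{proof}

\subsection{Convergence to a Wiener chaos}

For rare impurities, the variables $\tau_x/\|\tau_x\|_2$ are not uniformly square
integrable. We therefore approximate the kernels by step functions, which only
requires a central limit theorem for linear statistics. This is the method of
\cite[Chapter 11]{Jan}, which Cosco \cite{Cos} applied to polymers among Poisson
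impurities.

\begin{proposition}\label{prop:chaos}
The variables $\delta^{-|A'|/8}Z(A')$, $A'\subset A$, are bounded in $L^2$. They
converge jointly in law to
\[
\cZ(\mathbf a')=\sum_{k\ge0}\frac1{k!}\int_{S^k}\phi_D(\mathbf a',x_1,\dots,x_k)
\prod_{i=1}^k\big(\lambda W(\dd x_i)+h\,\dd x_i\big),
\]
where $\mathbf a'$ is the limit of $A'$.
\end{proposition}

\begin{proof}
Put $\zeta_x=\delta^{1/8}\tau_x$, so that $|\E\zeta_x|+\E\zeta_x^2\le C\delta^2$.
For real $u,v$ we have $\E(u+v\zeta_x)^2\le(1+\delta^2)u^2+C\delta^2v^2$.
Inequalities between nonnegative quadratic forms are preserved by tensor
products. Since $(1+\delta^2)^{|S|}$ is bounded, every kernel $g$ satisfies
\begin{equation}\label{eq:tensor}
\E\Big(\sum_{I\subset S}g(I)\zeta_I\Big)^2
\le C\sum_{I\subset S}(C\delta^2)^{|I|}g(I)^2.
\end{equation}

Let $Z'$ be defined like $Z$, with the field erased on $A$. Then
\[
\delta^{-|A'|/8}Z'(A')=\sum_{I\subset S\setminus A}\phi_\delta(A'\cup I)\,\zeta_I.
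\]
By \eqref{eq:tensor} and Lemma~\ref{lem:kernel}, the terms with $|I|\ge n$ have
second moment at most $\sum_{k\ge n}C^{k+1}(k!)^{-1/8}$. So the series is bounded
in $L^2$, and it suffices to treat finitely many orders.

View the kernel of order $k$ as a function on $(\R^2)^k$ that is constant on
lattice cells and vanishes on the diagonal cells. It converges almost everywhere
by (P2) and is bounded in $L^{9/4}$. Hence it converges in $L^2$ to
$\phi_D(\mathbf a',\cdot)\mathbf 1_{S^k}$. By \eqref{eq:tensor}, we may replace
it, with an arbitrarily small error, by a linear combination of indicators of
sets $R_1\times\dots\times R_k$, where the $R_i\subset S$ are disjoint rectangles.

The multilinear form of such an indicator is $\prod_i\sum_{x\in R_i}\zeta_x$.
Since $|\zeta_x|\le\delta^{1/8}$, Lindeberg's theorem and \eqref{eq:ab} show that
any finite family of these sums converges jointly to the variables
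$\lambda W(R_i)+h|R_i|$. The limiting products are the multiple integrals of the
indicators. By Fatou's lemma, these integrals satisfy the continuum form of
\eqref{eq:tensor}, so the approximation can also be removed in the limit.

Finally, $Z(A')=\sum_{A''\subset A}\tau_{A''}Z'(A'\triangle A'')$. After
multiplication by $\delta^{-|A'|/8}$, the term indexed by $A''$ has $L^2$ norm
$O(\delta^{3|A''|/4})$. Only $A''=\emptyset$ contributes to the limit.
\end{proof}

\subsection{Stability below the disorder scale}

\begin{lemma}\label{lem:stable}
If $\lambda=h=0$, then for any events $E=E_\delta$,
$\rP^{+,+}_{D,\xi^R}(E)-\rP^{+,+}_{D,0}(E)\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\mathrm E$ be the expectation for two independent samples of
$\rP^{+,+}_{D,0}$, with spins $(\sigma^1,\sigma^2)$ and $(\sigma^3,\sigma^4)$.
Then
\[
\rP^{+,+}_{D,\xi^R}(E)=\frac{Y}{Z(\emptyset)^2},\qquad
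Y=\mathrm E\Big[\mathbf 1_E\prod_{x\in S}
(1+\tau_x\sigma^1_x)(1+\tau_x\sigma^2_x)\Big].
\]
By Proposition~\ref{prop:chaos}, $Z(\emptyset)\to1$ in probability. Put
$V_n=\E\prod_{x\in S}\prod_{i\le n}(1+\tau_x\sigma_x^i)$. Since
$\E Y=\mathrm E[\mathbf 1_EV_2]$ and $\E Y^2=\mathrm E[\mathbf 1_{E\times E}V_4]$,
it is enough to prove that $\mathrm E|V_n-1|\to0$ for $n=2,4$.

Let $t_j=\E\tau_0^j$. Then $t_1=o(\delta^{15/8})$, and $t_j=o(\delta^{7/4})$ for
$j\ge2$. Expanding the logarithm at each site gives
\[
\log V_n=\sum_{\emptyset\ne J\subset\{1,\dots,n\}}T_J+O(\delta^{3/2}),
\qquad T_J=t_{|J|}\sum_{x\in S}\prod_{i\in J}\sigma_x^i.
\]
For fixed $s\in\R$ and $j=|J|$,
\[
\mathrm Ee^{sT_J}=\cosh(st_j)^{|S|}\sum_{I\subset S}\tanh(st_j)^{|I|}
\big(\av{\sigma_I}^+_{D,0}\big)^j.
\]
By Lemma~\ref{lem:kernel}, the sum of $(\av{\sigma_I}^+_{D,0})^j$ over $|I|=k$ is
at most $C^{k+1}\delta^{-7k/4}$ if $j\ge2$. By Cauchy--Schwarz, it is at most
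$C^{k+1}\delta^{-15k/8}$ if $j=1$. Thus $\mathrm Ee^{sT_J}\to1$ for every $s$.
Hence $V_n\to1$ in probability, and H\"older's inequality shows that
$\mathrm EV_n^2$ is bounded. This proves the claim.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Cavity formulas}

A superscript $(x)$ means that the field at $x$ is erased. The \emph{cavity
magnetization} $m_x=\av{\sigma_x}^{(x)}$ satisfies $|m_x|\le\tanh4\beta<1$. For a
normalized partition function $Z$, and for the spin means in finite or infinite
volume, we have
\begin{equation}\label{eq:cav}
Z=Z^{(x)}(1+\tau_xm_x),\qquad
\av{\sigma_y}-\av{\sigma_y}^{(x)}
=\frac{\tau_x\av{\sigma_x;\sigma_y}^{(x)}}{1+\tau_xm_x}.
\end{equation}
In particular, $\log Z$ is a bounded function of the field. Let
$\psi_\nu(m)=\E\log(1+\tau_0m)$. For $|m|\le\tanh4\beta$,
\begin{equation}\label{eq:psi}
\psi_\nu(m)=m\,\E\tau_0-\tfrac12m^2\,\E\tau_0^2+O(|m|^3\,\E\tau_0^2),\qquad
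|\psi_\nu'(m)|\le|\E\tau_0|+C|m|\,\E\tau_0^2.
\end{equation}
Suppose that the field is i.i.d.\ on a finite set $S$, with law
$\nu^s=(1-s)\nu^0+s\nu^1$, and zero elsewhere. Differentiating the product measure
in $s$ and using \eqref{eq:cav}, we obtain
\begin{equation}\label{eq:interp}
\E_{\nu^1}\log Z-\E_{\nu^0}\log Z
=\sum_{x\in S}\int_0^1\E_{\nu^s}\big[(\psi_{\nu^1}-\psi_{\nu^0})(m_x)\big]\,\dd s.
\end{equation}

\begin{lemma}\label{lem:moment}
Let the $\xi_x$ be independent, with $|\E\tau_x|\le C_0\delta^{15/8}$ and
$\E\tau_x^2\le C_0\delta^{7/4}$ for all $x$. For small $\delta$,
$\|\av{\sigma_0}_\xi\|_4\le C\delta^{1/8}$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Let $\mathcal N\le1$ be the supremum of $\|\av{\sigma_0}_\xi\|_4$ over all such
fields. This class is stable under translations and under erasing fields. Fix
$\rho\in(0,1)$. By \eqref{eq:infl}, erasing the field outside $B(0,\rho)$ changes
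$\av{\sigma_0}_\xi$ by at most $C(\delta/\rho)^{1/8}$.

Start from zero field, where $\av{\sigma_0}=0$, and switch on the fields in
$B(0,\rho)$ one at a time. By \eqref{eq:cav}, the increment at $x$ is
\[
\Delta_x=c_x\Big(\tau_x-\frac{\tau_x^2u_x}{1+\tau_xu_x}\Big).
\]
Here $c_x$ and $u_x$ depend only on the earlier fields, $|u_x|\le\tanh4\beta$,
$\|u_x\|_4\le\mathcal N$, and $0\le c_x\le\Gamma_x:=C(1+|x|/\delta)^{-1/4}$. Note
that $\sum_{x\in B(0,\rho)}\Gamma_x^k\le C(\rho/\delta)^{2-k/4}$ for $k=1,2,4$.

The sum of the conditional means of the $\Delta_x$ therefore has $L^4$ norm at most
\[
C\sum_x\Gamma_x\big(\delta^{15/8}+\delta^{7/4}\mathcal N\big)
\le C\rho^{7/4}(\delta^{1/8}+\mathcal N).
\]
Since $|\Delta_x|\le C\Gamma_x|\tau_x|$, Rosenthal's martingale inequality bounds
the fourth moment of the remaining martingale by
\[
C\Big(\delta^{7/4}\sum_x\Gamma_x^2\Big)^2+C\delta^{7/4}\sum_x\Gamma_x^4
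\le C\delta^{1/2}.
\]
Thus $\mathcal N\le C(\delta/\rho)^{1/8}+C\rho^{7/4}\mathcal N$. Choose $\rho$ so
that $C\rho^{7/4}\le1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:local}: convergence of the local observables}

Fix $R$ and use the notation of Section~\ref{sec:chaos}. We first check that
$\cZ(\emptyset)>0$ almost surely. Apply \eqref{eq:interp} to $Z(\emptyset)$, with
$\nu^0$ the point mass at zero and $\nu^1=\nu_\delta$. By Lemma~\ref{lem:moment}
and \eqref{eq:infl}, $\|m_x\|_2\le C\delta^{1/8}$ for $x\in S$. By \eqref{eq:psi},
each site contributes $O(\delta^2)$, so $\E\log Z(\emptyset)\ge-C$. Since also
$\E Z(\emptyset)\le C$, we get $\E|\log Z(\emptyset)|\le C$, which proves the claim.

We may now take ratios in Proposition~\ref{prop:chaos}. Thus
$\delta^{-1/8}\av{\sigma_0}^+_{D,\xi^R}$ converges in law, to a limit depending
only on $R,\lambda,h$. By \eqref{eq:infl}, this variable differs from
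$\delta^{-1/8}\av{\sigma_0}_\xi$ by at most $CR^{-1/8}$. Letting $R\to\infty$
proves convergence in law in infinite volume. Lemma~\ref{lem:moment} gives
convergence of the first two moments.

Next let $x=x_\delta$ converge to a point of norm $L>0$, and take $R>10L$. The
variables $\delta^{-1/4}\av{\sigma_0;\sigma_x}^+_{D,\xi^R}$ converge in law and
are bounded by \eqref{eq:cov}, so their means converge. By rotation invariance of
$\phi_D$ and $W$, the limit depends only on $L,R,\lambda,h$.

Under any measure that is $\xi$-Gibbs in $S$, the covariance of $\sigma_0$ and
$\sigma_x$ equals the covariance of the two functions
\[
\sigma\mapsto\av{\sigma_0}^\sigma_{B(0,L/3),\xi},\qquad
\sigma\mapsto\av{\sigma_x}^\sigma_{B(x,L/3),\xi}.
\]
They depend only on the spins in $B(0,2L)$, and their oscillations are at most
$C(\delta/L)^{1/8}$. By Lemma~\ref{lem:mix}, the total variation distance between
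$\mu_\xi$ and $\mu^+_{D,\xi^R}$ on $B(0,2L)$ tends to zero as $R\to\infty$,
uniformly in $\xi$ and small $\delta$. The same is then true of the difference of
the two rescaled covariances. Hence $\delta^{-1/4}\E\av{\sigma_0;\sigma_x}_\xi$
has a limit $G(L)$. As the sequence $x_\delta$ was arbitrary, the convergence is
locally uniform and $G$ is continuous. \qed

\subsection{Proof of Theorem~\ref{th:free}: convergence of the free energy}
\label{sec:free}

Apply \eqref{eq:interp} to $Z_\Lambda$. Let $d_x$ be the distance from $x$ to the
vertices outside $\Lambda$, and let $m_x^\infty$ be the cavity magnetization in
infinite volume. By \eqref{eq:infl}, $|m_x-m_x^\infty|\le C(\delta/d_x)^{1/8}$.
Letting $\Lambda$ increase along squares shows that $f$ exists and that
\begin{equation}\label{eq:f}
f(\nu^1)-f(\nu^0)
=\int_0^1\E_{\nu^s}\big[(\psi_{\nu^1}-\psi_{\nu^0})(m_0^\infty)\big]\,\dd s.
\end{equation}

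Suppose that $\nu^i$ satisfies (a) and (b) with parameters $(\lambda_i,h_i)$ for
$i=0,1$. Then so does $\nu^s$, with $(\lambda_s^2,h_s)$ affine in $s$. By
\eqref{eq:cav}, $\|m_0^\infty-\av{\sigma_0}_\xi\|_2=O(\delta^{7/8})$, so the
moment limits of Theorem~\ref{th:local} hold for $m_0^\infty$. By \eqref{eq:psi},
Lemma~\ref{lem:moment} and dominated convergence,
\begin{equation}\label{eq:grad}
\frac{f(\nu^1)-f(\nu^0)}{\delta^2}\to\int_0^1\Big[(h_1-h_0)U(\lambda_s,h_s)
-\frac{\lambda_1^2-\lambda_0^2}2\,Q(\lambda_s,h_s)\Big]\dd s.
\end{equation}
Taking for $\nu^0$ the point mass at zero shows that $\delta^{-2}f(\nu_\delta)$
has a limit $F$, which depends only on $(\lambda,h)$.

Theorem~\ref{th:local} holds along every sequence satisfying (a) and (b), so a
diagonal argument shows that $U$ and $Q$ are continuous. Then \eqref{eq:grad}
shows that $F$ is $C^1$ in $(\lambda^2,h)$, with gradient $(-Q/2,U)$. Describing
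the same laws with the mesh $\delta/s$ gives
$F(s^{7/8}\lambda,s^{15/8}h)=s^2F(\lambda,h)$. Differentiation at $s=1$ yields
$2F=\frac{15}8hU-\frac78\lambda^2Q$, which is the stated formula.

To prove \eqref{eq:finite}, take $\Lambda=L\Omega$ and compare \eqref{eq:interp}
with \eqref{eq:f}. The bound on $\psi'_\nu$ and Lemma~\ref{lem:moment} give
\begin{equation}\label{eq:size}
\Big|\E\log Z_\Lambda-\sum_{x\in\Lambda}f(\nu_\delta)\Big|
\le C\delta^2\sum_{x\in\Lambda}\big(d_x^{-1/8}+d_x^{-1/4}\big)\le CL^{15/8}.
\end{equation}
The last step uses that at most $CLt/\delta^2$ vertices have $d_x\le t$, for
$t\ge\delta$.

Now choose the fields \eqref{eq:CSZ} with $\omega$ Gaussian. Bowditch and Sun
\cite[Lemma 2.2]{BS} show that
\[
\widetilde Z=\exp\big(-\tfrac12\lambda^2\delta^{-1/4}|L\Omega|\big)\,
\av{e^{\sum_{x\in\Lambda}\xi_x\sigma_x}}^+_{\Lambda,0}
\]
converges in law to $\cZ_{L\Omega}$, together with all its positive and negative
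moments. Here $|L\Omega|$ is the area. Hence
$\E\log\widetilde Z\to\E\log\cZ_{L\Omega}$. The set $\Lambda$ has
$\delta^{-2}|L\Omega|+O(\delta^{-1})$ vertices, and
$\E\log\cosh\xi_0=\frac12\lambda^2\delta^{7/4}+O(\delta^{7/2})$. Therefore
$\E\log\widetilde Z-\E\log Z_\Lambda\to0$. Letting $\delta\to0$ in
\eqref{eq:size} proves \eqref{eq:finite}. \qed

\subsection{Proof of Theorem~\ref{th:mass}: convergence of the decay rate}

In this section $\lambda=1$ and $h=0$. We shall prove the theorem with
\begin{equation}\label{eq:M}
\sM=\liminf_{L\to\infty}\Big(-\frac1L\log G(L)\Big),
\end{equation}
which is universal by Theorem~\ref{th:local}. Recall that
$4\delta^{-1/4}\bP(x\lr y)-G(|x-y|)\to0$, locally uniformly in $|x-y|>0$.

We use the Lov\'asz local lemma \cite[Chapter 5]{AS} in the following form.
Suppose that $n$ events have probability at most $1/100$ each, and that each is
independent of the family of all but at most $30$ of the others. Then none of
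them occurs with probability at least $2^{-n}$.

\subsubsection{Gluing estimates}

Let $\ell\le1$ be a multiple of $\delta$, and call the points of $\ell\Z^2$
\emph{sites}. For a site $y$, put
\[
\mathcal C_y=\cO(y,2\ell/3),\qquad\mathcal A_y=\{y\lr B(y,2\ell)^c\}.
\]
Circuits realizing $\mathcal C_y$ and $\mathcal C_{y'}$ at neighboring sites must
meet, since their interiors overlap and neither contains the other. A path
realizing $\mathcal A_y$ meets any circuit realizing $\mathcal C_y$. Given
$c_0\in(0,1)$, call $y$ \emph{good} if, for all $b,b'$,
\[
\rP^{b,b'}_{B(y,4\ell),\xi}(\mathcal C_y)\ge c_0
\qquad\text{and}\qquad
\rP^{b,b'}_{B(y,4\ell),\xi}(\mathcal A_y)\ge c_0\delta^{1/8}.
\]
Otherwise $y$ is \emph{bad}. This depends only on the field in $B(y,4\ell)$. At a
good site, the same bounds hold under $\rP_\xi$.

\begin{lemma}\label{lem:good}
One can fix $c_0$ so that, for every $p>0$, there is $\ell_0\in(0,1)$ with
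$\PP(y\text{ is bad})\le p$ whenever $\ell\le\ell_0$ and $\delta\le\ell_0\ell$.
\end{lemma}

\begin{proof}
Take $y=0$ and any sequence with $\ell\to0$ and $\delta/\ell\to0$. Dilate the
plane by $1/\ell$. With the new mesh $\delta/\ell$, the fields satisfy (a) and (b)
with $\lambda=h=0$. We apply Section~\ref{sec:chaos} with $R=4$.

Lemmas~\ref{lem:rsw} and~\ref{lem:mix} give $\rP^{+,+}_{D,0}(\mathcal C_0)\ge2c$
for an absolute $c>0$. By Lemma~\ref{lem:stable},
$\rP^{+,+}_{D,\xi^R}(\mathcal C_0)\ge c$ with probability tending to one. By
Proposition~\ref{prop:chaos}, applied to $\xi$ and to $-\xi$,
\[
(\delta/\ell)^{-1/8}\av{\sigma_0}^\pm_{D,\xi^R}\to\pm\phi_D(0)
\quad\text{in probability},
\]
and $\phi_D(0)>0$ by (P1). So \eqref{eq:rep} gives
$\rP^{+,-}_{D,\xi^R}(\mathcal A_0)\ge c\delta^{1/8}$ with probability tending to
one. Both events are determined in $B(0,3)$. Lemma~\ref{lem:mix} transfers the
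bounds to all boundary conditions on $B(0,4)$, at the cost of an absolute
constant.
\end{proof}

\begin{lemma}\label{lem:M}
We have $G>0$ on $(0,\infty)$, and $0<\sM<\infty$.
\end{lemma}

\begin{proof}
Take $\ell_0$ for $p=1/100$. Given $L>0$, let $k=\lceil L/\ell_0\rceil$ and
$\ell=\delta\lfloor L/(k\delta)\rfloor$. For small $\delta$, the local lemma shows
that the sites $(j\ell,0)$, $0\le j\le k$, are all good with probability at least
$2^{-k-1}$. In that case FKG gives
$\rP_\xi(0\lr(k\ell,0))\ge c_0^{k+3}\delta^{1/4}$. Thus $G(L)\ge ce^{-CL}$.

If $x$ is at distance at least $1$ from a square $\Lambda\ni0$, then
\eqref{eq:arm} and monotonicity give
\begin{equation}\label{eq:twoinf}
\rP_\xi(0\lr x)\le C\delta^{1/8}\,\rP^{+,-}_{\Lambda,\xi}(0\lr\Lambda^c).
\end{equation}
We may compute $G$ with Gaussian fields. Then \eqref{eq:twoinf}, \eqref{eq:rep}
and \eqref{eq:DHX} yield $G(L)\le Ce^{-cL}$ for large $L$.
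\end{proof}

The point of the next lemma is that $\gamma$ can be small while $\kappa$ is large.

\begin{lemma}\label{lem:glue}
\textup{(i)} Let $\gamma\in(0,1/10)$ and $\kappa>0$. There is
$\theta\in(0,\gamma]$ such that the following holds for all large $L$, all small
$\delta$ and all $z\in\R^2$, with $r=\theta L$. There are a deterministic set
$\mathcal G_z\subset B(z,2r)$ of at most $L^2$ vertices and an event $H_z$,
depending on the field in $B(z,2r)$, such that $\PP(H_z^c)\le e^{-\kappa L}$ and,
on $H_z$,
\[
\rP_\xi(\cO(z,r))\ge e^{-\gamma L},\qquad
\max_{a\in\mathcal G_z}\rP_\xi(\cO_a(z,r))\ge e^{-\gamma L}\delta^{1/8}.
\]
\textup{(ii)} Let $R\ge1$ and $p'>0$. There is $c>0$ such that the following holds
for small $\delta$ and every vertex $x$. On an event $H'_x$ of probability at
least $1-p'$, depending on the field in $B(x,2R)$, we have
$\rP_\xi(\cO_x(x,R))\ge c\delta^{1/8}$.
\end{lemma}

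\begin{proof}
(i) Let $p$ be small, take $\ell_0$ from Lemma~\ref{lem:good}, and choose
$\ell\in[\ell_0/2,\ell_0]$. Put $n=r/\ell$ and suppose that $n\ge100$. Among any
$k$ sites there are at least $k/200$ whose mutual distances exceed $8\ell$. So
$k$ given sites are all bad with probability at most $p^{k/200}$.

Let $\mathcal G_z$ be the set of sites with $1.1r\le|y-z|\le1.9r$. It has at most
$25n^2$ elements. Let $H_z$ be the event that it contains at least $n/4$ disjoint
nearest neighbor circuits of good sites around $z$. If $H_z$ fails, planar duality
gives a self-avoiding path of sites across this annulus, with diagonal steps
allowed, that has fewer than $n/4$ good sites. Such a path has $k\ge n/2$ sites,
and at least half of them are bad. Hence
\begin{equation}\label{eq:peierls}
\PP(H_z^c)\le Cn\sum_{k\ge n/2}16^kp^{k/400}.
\end{equation}

On $H_z$, one of the good circuits has at most $100n$ sites. If $\mathcal C_y$
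occurs at all of them, the union of the small open circuits is connected and
contains a circuit realizing $\cO(z,r)$. If $\mathcal A_a$ also occurs at one of
these sites $a$, then $\cO_a(z,r)$ occurs. By FKG, the two probabilities in the
statement are at least $c_0^{100n}$ and $c_0^{100n+1}\delta^{1/8}$.

It remains to choose the constants. First take $\gamma'\le\gamma/10$ with
$c_0^{300\gamma'}\ge e^{-\gamma}$. Next take $p$ so small that \eqref{eq:peierls}
is at most $e^{-\kappa n/\gamma'}$. This does not affect $c_0$. Finally set
$\theta=\gamma'\ell_0$. Then $\gamma'L\le n\le2\gamma'L$, and (i) follows.

(ii) By translation invariance take $x=0$. Use the same construction with $z=0$,
$r=R$ and $\ell_0\le1/100$. Let $H'_0$ be the event that $H_0$ occurs and that a
nearest neighbor path of good sites joins $0$ to $B(0,1.9R)^c$. If there is no
such path, then either $0$ is bad or a circuit of bad sites, with diagonal steps
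allowed, surrounds it. This has probability at most
$p+\sum_{k\ge4}k8^kp^{k/200}$. Together with \eqref{eq:peierls}, this gives
$\PP(H'_0)\ge1-p'$ for small $p$. On $H'_0$, apply FKG to $\mathcal A_0$ and to
the events $\mathcal C_y$ along the path and one good circuit. Their number is at
most $C(R/\ell_0)^2$.
\end{proof}

\subsubsection{The upper bounds}

For $R\ge1$ let
\[
\alpha(R)=\sup_{z\in\R^2}\bP\big(B(z,1)\lr B(z,R)^c\big).
\]
We claim that for every $\gamma>0$ there are $C,\delta_0>0$ such that
\begin{equation}\label{eq:upper}
\alpha(R)\le Ce^{-(\sM-\gamma)R}\qquad\text{for all }R\ge1,\ \delta\le\delta_0.
\end{equation}

\paragraph{A fixed large scale.}
We compare connections between discs with connections between points. For a
uniform field, such a comparison is \cite[Proposition 2.8]{JK}. Apply
Lemma~\ref{lem:glue}(i) with a small $\gamma$ and $\kappa=\sM+1$. A path leaving
$B(z,L)$ visits $B(z',r)$ for one of $C/\theta$ fixed points $z'$ with $|z'-z|=L$.
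On $H_z\cap H_{z'}$, FKG gives
\[
e^{-2\gamma L}\delta^{1/4}\,\rP_\xi\big(B(z,r)\lr B(z',r)\big)
\le\sum_{a\in\mathcal G_z,\ a'\in\mathcal G_{z'}}\rP_\xi(a\lr a').
\]
Here $L-4r\le|a-a'|\le L+4r$. Averaging over the field, we find for large $L$
\[
\limsup_{\delta\to0}\alpha(L)\le\frac C\theta
\Big(L^4e^{2\gamma L}\sup_{s\ge(1-4\gamma)L}G(s)+e^{-\kappa L}\Big).
\]
Since $\gamma$ is arbitrary, \eqref{eq:M} implies
\begin{equation}\label{eq:seed}
\limsup_{L\to\infty}\frac1L\log\Big(\limsup_{\delta\to0}\alpha(L)\Big)\le-\sM.
\end{equation}

\paragraph{Submultiplicativity.}
We adapt Hammersley's argument \cite{Ham}. Let $\gamma\in(0,1)$, $L\ge1/\gamma$
and $B_i=B(z,(1+i\gamma)L)$. Consider a path from $B(z,1)$ to the complement of
$B(z,R+(1+3\gamma)L)$. Its first part realizes $E=\{B(z,1)\lr B(z,L)^c\}$, which
is determined in $B_1$. After its last visit to $B_3$, it joins $B(z',1)$ to
$B(z',R)^c$ outside $B_3$, for one of $CL$ fixed points $z'\in\partial B_3$. Let
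$E'$ be the event that such a last part exists. Then $\bP(E')\le CL\alpha(R)$.

Let $K$ be a constant, depending only on $\gamma$, for which Lemma~\ref{lem:mix}
applies to $B_1\subset B_2$ and to $B_2\subset B_3$. Put
$X=\max_{b,b'}\rP^{b,b'}_{B_2,\xi}(E)$. Then
\[
\rP_\xi(E\cap E')\le X\,\rP_\xi(E'),\qquad X\le K^2\rP_\xi(E).
\]
Let $\xi'$ be $\xi$ with the field in $B_2$ erased. The density of $\mu_\xi$ with
respect to $\mu_{\xi'}$ is a function of the spins in $B_2$. By
Lemma~\ref{lem:mix}, its conditional mean given the spins outside $B_3$ lies in
$[K^{-1},K]$. So $\rP_\xi(E')$ and $\rP_{\xi'}(E')$ agree within a factor $K^2$.
Since $X$ and $\xi'$ are independent, $\bP(E\cap E')\le K^6\,\bP(E)\bP(E')$. We
have shown that
\begin{equation}\label{eq:sub}
\alpha\big(R+(1+3\gamma)L\big)\le CK^6L\,\alpha(L)\,\alpha(R).
\end{equation}
By \eqref{eq:seed}, we can fix $L$ so that $CK^6L\alpha(L)\le e^{-(\sM-\gamma)L}$
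for all small $\delta$. Iterating \eqref{eq:sub} gives exponential decay at rate
$(\sM-\gamma)/(1+3\gamma)$. As $\gamma$ is arbitrary, \eqref{eq:upper} follows.

\paragraph{Conclusion.}
For $|x|\ge3$, \eqref{eq:arm} gives $\bP(0\lr x)\le C\delta^{1/4}\alpha(|x|-1)$.
For $\Lambda=[-R,R]^2$ with $R\ge3$ and $\gamma<1/10$, Lemma~\ref{lem:mix} and
\eqref{eq:arm} give
\[
\E\,\rP^{+,-}_{\Lambda,\xi}(0\lr\Lambda^c)
\le C_\gamma\,\bP\big(0\lr B(0,(1-\gamma)R)^c\big)
\le C'_\gamma\,\delta^{1/8}\alpha\big((1-\gamma)R\big).
\]
Distances between $1$ and $3$ are covered by \eqref{eq:infl} and \eqref{eq:cov}.
By \eqref{eq:rep} and \eqref{eq:upper}, both upper bounds of the theorem hold.

\subsubsection{The lower bounds}

Fix $\gamma\in(0,1/10)$. Take $\theta$ from Lemma~\ref{lem:glue}(i) with
$\kappa=2\sM+3$, and write $r=\theta L$.

\paragraph{Confined connections in every direction.}
Since $\sM>0$, we can choose $\gamma_1\in(0,\gamma)$ with
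\begin{equation}\label{eq:g1}
(\sM-\gamma_1)(1+\theta/4)>\sM+\gamma_1.
\end{equation}
By \eqref{eq:M}, there are arbitrarily large $L$ with
$G(L)\ge e^{-(\sM+\gamma_1)L}$. For such $L$, small $\delta$ and all
$y,y'\in\R^2$ with $|y-y'|=L$, two uses of \eqref{eq:arm} give
\[
\bP\big(B(y,1)\lr B(y',1)\big)\ge ce^{-(\sM+\gamma_1)L},
\]
with $c$ absolute. Let $E(y,y')$ be the event that this connection occurs inside
the lens
\[
B(y,L+r/4)\cap B(y',L+r/4).
\]
The $\bP$-probability that a connecting path leaves the lens is at most
$2\alpha(L+r/4)$. By \eqref{eq:upper} with $\gamma_1$ and by \eqref{eq:g1}, this
is negligible for large $L$. Hence $\bP(E(y,y'))\ge e^{-(\sM+2\gamma)L}$.

Let $\Lambda(y,y')$ be the $r/5$-neighborhood of the lens, and put
\[
X(y,y')=\min_{b,b'}\rP^{b,b'}_{\Lambda(y,y'),\xi}\big(E(y,y')\big).
\]
This variable depends only on the field in $\Lambda(y,y')$. By
Lemma~\ref{lem:mix}, $X\le\rP_\xi(E(y,y'))\le K(\theta/15)^2X$. We now fix $L$ so
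large that Lemma~\ref{lem:glue}(i) applies, $r\ge10$, and for small $\delta$
\begin{equation}\label{eq:X}
\E X(y,y')\ge e^{-(\sM+3\gamma)L}\ge e^{-(\sM+1)L}
\qquad\text{whenever }|y-y'|=L.
\end{equation}

\paragraph{A chain of lenses.}
Let $x$ be a vertex with $|x|\ge10L$. Put $v=x/|x|$, $T=L+r$,
$k=\lfloor|x|/T\rfloor$ and $z_j=jTv$. For $1\le j\le k$, let $E_j$ and $X_j$ be
the event and the variable above for $y=z_{j-1}+rv/2$ and $y'=z_j-rv/2$. Then
$X_j$ depends only on the field in the slab
\[
\Sigma_j=\{z:(j-1)T\le z\cdot v<jT\}.
\]
We use this notation for all $j\in\Z$.

A circuit realizing $\cO(z_j,r)$ joins the paths realizing $E_j$ and $E_{j+1}$.
The resulting chain goes from $B(0,2L)$ to $B(x,2L)$. Consequently
\begin{equation}\label{eq:chain}
\cO_0(0,2L)\cap\cO_x(x,2L)\cap\bigcap_{j=1}^kE_j\cap\bigcap_{j=1}^{k-1}\cO(z_j,r)
\subset\{0\lr x\}.
\end{equation}
Take $H'_0,H'_x$ from Lemma~\ref{lem:glue}(ii), with $R=2L$ and
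$p'=e^{-10(\sM+1)L}/100$. Let $H$ be the intersection of the $k+1$ events
$H'_0,H'_x,H_{z_1},\dots,H_{z_{k-1}}$. By \eqref{eq:chain} and FKG,
\begin{equation}\label{eq:prod}
\bP(0\lr x)\ge c\,\delta^{1/4}e^{-\gamma Lk}\,
\E\Big[\mathbf 1_H\prod_{j=1}^kX_j\Big],
\end{equation}
where $c>0$ does not depend on $x$ or $\delta$.

\paragraph{Tilting the field.}
Let $\widetilde\PP$ have density $\prod_j(X_j/\E X_j)$ with respect to $\PP$. The
fields in different slabs remain independent. By \eqref{eq:X} and $X_j\le1$, the
probability of an event that depends on $n$ slabs increases by a factor at most
$e^{n(\sM+1)L}$.

Each $H_{z_j}$ depends on two slabs, so
$\widetilde\PP(H_{z_j}^c)\le e^{-L}\le1/100$. Each of $H'_0,H'_x$ depends on at
most ten consecutive slabs, so it also fails with $\widetilde\PP$-probability at
most $1/100$. Each of the $k+1$ events shares a slab with at most twelve others.
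The local lemma gives $\widetilde\PP(H)\ge2^{-k-1}$. Since $kL\le|x|$ and
$2\le e^{\gamma L}$, \eqref{eq:X} and \eqref{eq:prod} yield
\[
\bP(0\lr x)\ge c\,\delta^{1/4}2^{-k-1}e^{-(\sM+4\gamma)Lk}
\ge\tfrac c2\,\delta^{1/4}e^{-(\sM+5\gamma)|x|}.
\]
The range $1\le|x|\le10L$ is covered by Theorem~\ref{th:local}, because $G>0$. As
$\gamma$ is arbitrary, this is the lower bound for the covariance. The lower bound
for the boundary influence follows from \eqref{eq:twoinf}, with $x$ on an axis at
distance between $1$ and $2$ from the square. \qed

\subsection{Proof of Corollary~\ref{cor}: the amplitudes}

Set $\delta=\eps^{8/7}$. For real $y$,
\[
|\tanh y-y|\le\min(|y|,|y|^3),\qquad
|\log\cosh y-y^2/2|\le\min(y^2,y^4).
\]
By dominated convergence, $\E\tau_0^2\sim\eps^2$, $\E\tau_0=o(\eps^{15/7})$ and
$\E\log\cosh\xi_0=\eps^2/2+o(\eps^{16/7})$. So (a) and (b) hold with $\lambda=1$
and $h=0$. Theorems~\ref{th:local} and~\ref{th:free} give the first two statements
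with $\mathsf A=\frac7{16}Q(1,0)$. The statement on $\mathcal I_N$ follows from
Theorem~\ref{th:mass}.

Let $g_\delta(x)=\delta^{-1/4}\E\av{\sigma_0;\sigma_x}_\xi$ for $x\in\delta\Z^2$.
By \eqref{eq:cov} and Theorem~\ref{th:mass},
$g_\delta(x)\le C(\delta+|x|)^{-1/4}e^{-c|x|}$. Hence
\[
\eps^2\sum_x\E\av{\sigma_0;\sigma_x}_\xi=\delta^2\sum_xg_\delta(x)
\longrightarrow\mathsf B:=\int_{\R^2}G(|x|)\,\dd x\in(0,\infty).
\]

It remains to see that $\mathsf A>0$. For this we may take $\omega$ Gaussian and
use the argument of Schwartz and Soffer \cite{SS}. By Bessel's inequality and
Gaussian integration by parts,
\[
\delta^{-1/4}\E\big[\av{\sigma_0}_\xi^2\big]
\ge\delta^{-1/4}\sum_x\big(\E[\omega_x\av{\sigma_0}_\xi]\big)^2
=\delta^2\sum_xg_\delta(x)^2.
\]
Therefore $Q(1,0)\ge\int_{\R^2}G(|x|)^2\,\dd x>0$. \qed

\end{document}
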